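# Finite-time pinch-off of viscous jets with inertia for a dense set of smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the Eggers–Dupont slender-jet equations, with inertia, viscosity and surface tension, can pinch off in finite time. The data for which this happens are dense in $C^\infty$. We also construct real-analytic data that pinch off at a single point, with minimal radius comparable to the time remaining.

## 1. Introduction

A thin viscous liquid thread with radius $h(z,t)>0$ and axial velocity $u(z,t)$ is described at leading order by the slender-jet equations [8]

$$
h_t+uh_z=-\tfrac12 hu_z,\qquad u_t+uu_z=-\Big(\frac1h\Big)_z+\frac{(h^2u_z)_z}{h^2},\qquad z\in\mathbb R/2\pi\mathbb Z. \tag{1}
$$

Any positive viscosity, surface tension and period reduce to (1) by scaling. A smooth solution *pinches off* at time $T_*<\infty$ if $\min_z h(z,t)\to0$ as $t\uparrow T_*$.

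### Previous results

Eggers [7] found a self-similar pinching profile for (1), and Brenner, Lister and Stone [1] found further ones. These profiles, and their stability properties [6], were obtained numerically. When inertia is dropped, the stress is constant in space and the system reduces to a family of ODEs. For that reduced model, finite-time breakup and similarity solutions are due to Renardy [11] and Papageorgiou [10].

For (1) itself, Constantin, Drivas, Nguyen and Pasqualotto [4] proved that a singularity can form only if the radius vanishes. This left open whether the radius ever vanishes in finite time. For the full free-boundary problems, collapse of a uniform viscous filament has been excluded [5], and unstable manifolds of the inviscid cylinder have recently been constructed [12]. To my knowledge, no smooth solution of (1) has been proved to pinch off.

### New results

Put $r_n=2^{-n!}$. Given a nondecreasing sequence of integers $k_n\ge2$ with $k_n\to\infty$, define the $C^\infty$ periodic function

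$$
\Phi(z)=\sum_{n\ge1}r_n^{\,k_n+1/8}\cos(z/r_n).
$$

**Theorem 1.** *Let $\bar h>0$ and $\bar u$ be any smooth periodic functions, and let $k_n\to\infty$ slowly enough that (17) below holds. Then for every $\delta\neq0$ with $\bar h+\delta\Phi>0$, the solution of (1) with data $(\bar h+\delta\Phi,\bar u)$ pinches off in finite time. A single sequence $(k_n)$ works for all real-analytic $(\bar h,\bar u)$.*

*In particular, the data that pinch off in finite time are dense in $C^\infty$. They include arbitrarily small perturbations of any cylinder at rest.*

**Theorem 2.** *There are real-analytic data whose solution pinches off at a time $T_*<\infty$ and satisfies, for some $c>0$ and all $t<T_*$, $|z|\le\pi$,*

$$
\frac{T_*-t}{200}\le \min h(\cdot,t)=h(0,t)\le\frac{T_*-t}{50},\qquad h(z,t)\ge c|z|^{1/11}.
$$

These theorems concern the leading-order system (1), in which the curvature is $1/h$. They do not cover the variant with the full mean curvature, and they do not assert convergence to Eggers' profile.

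### The idea

With $\rho=h^2$, system (1) is the compressible Navier–Stokes system with viscosity $\rho$ and pressure $-\sqrt\rho$. For viscosity proportional to $\rho$ and positive pressure, Cao, Li and Zhu [3] prove global regularity of radial flows outside a ball. Their key observation is that the Bresch–Desjardins effective velocity [2] solves a damped transport equation, which they integrate along particle paths and combine with parabolic estimates for $u$.

For (1), the effective velocity $v=u+(\log\rho)_z$ satisfies the same equation with the opposite sign:

$$
v_t+uv_z=\frac{v-u}{2h}.
$$

Small-scale structure in $v$ is therefore amplified by $e^s$, where $s=\int dt/(2h)$ along a particle path. Section 3 shows that a global solution must have many particles that stay moderately thin while $s$ becomes very large. Section 4 shows that, near one of these particles, the initial radius must then be very close to a polynomial. The ripple $\Phi$ rules this out. Theorem 2 is proved separately, by shooting.

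## 2. Mass coordinates

We use the following result of [4] (Theorem 1.1(ii) and the local theory in its appendix). For $k\ge3$, data in $H^k$ with $h_0>0$ have a unique local $H^k$ solution, which continues as long as $h$ is bounded away from zero. Thus smooth data have a smooth solution on a maximal interval $[0,T_*)$, and $\inf h=0$ if $T_*<\infty$. In Section 6 we also use the standard continuous dependence of smooth solutions on their data, on compact subintervals of $[0,T_*)$.

Label the particles by the mass coordinate $x\in\mathbb R/M\mathbb Z$, where $dx=\rho\,(dz-u\,dt)$ and $M=\int h_0^2\,dz$. From now on $\partial_t$ is taken at fixed $x$. With $\tau=1/\rho$, system (1) becomes

$$
\tau_t=u_x,\qquad u_t=\sigma_x,\qquad \sigma=h+\rho^2u_x=h-\rho_t. \tag{2}
$$

Let $q=\tau_t/\tau=\rho u_x$. Then $\int\tau\,dx=2\pi$, and the energy $E=\int(u^2/2+2/h)\,dx$ satisfies $E'=-\int q^2dx$. Hence $a=|q|+1/h$ satisfies

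$$
|\sigma\tau|=|1/h+q|\le a,\qquad \int_0^T\!\!\int a^2\,dx\,dt\le 2E_0+4\pi T. \tag{3}
$$

Define potentials for $u$ and for $v=u+\rho_x$, and the amplification exponent, by

$$
U=\int_0^xu_0\,dx'+\int_0^t\sigma\,dt',\qquad V=U+\rho,\qquad s(x,t)=\int_0^t\frac{dt'}{2h(x,t')}.
$$

Then $U_x=u$, $V_x=v$, and

$$
V_t=h=\sqrt{V-U},\qquad |U(x,t)-U(y,t)|\le\sqrt{2E_0|x-y|}\quad\text{for } |x-y|\le M. \tag{4}
$$

**Lemma 3.** *We have $h\le C+t/2$, with $C$ depending on the data. If $T_*<\infty$, the solution pinches off at $T_*$.*

*Proof.* Let $m(t)=\max_x\rho$. Since $\min_x\rho\le M/2\pi$, (4) gives

$$
m(t)\le M/2\pi+\operatorname{osc}_{[0,M]}U+\operatorname{osc}_{[0,M]}V\le C+\int_0^t\sqrt m\,dt'.
$$

This proves the first claim.

If $T_*<\infty$, then $V_t$ is bounded, so $V$ converges uniformly as $t\uparrow T_*$. Also $U_t=h+\rho q\in L^2_{x,t}$, and the functions $U(\cdot,t)$ are equicontinuous. So $U$ converges uniformly too. Hence $\rho$ extends continuously to $t=T_*$, and by the continuation criterion it has a zero there. ∎

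## 3. Global solutions have large amplification

**Proposition 4.** *There is an absolute constant $C$ such that every smooth solution on $[0,T]$ satisfies*

$$
\int_0^T\!\!\int\frac{\tau}{s}\,\log_+^2\Big(\frac{t}{12h}\Big)\,dx\,dt\le C(E_0+T).
$$

*Proof.* We double the time variable, in the spirit of Kruzhkov's method. For $0<t_1<t_2<T$, write $f_i=f(x,t_i)$, $\partial_i=\partial_{t_i}$ and $d=t_2-t_1$. Set

$$
H=\int_{t_1}^{t_2}h\,dt,\qquad W=U_2-U_1=H+\rho_1-\rho_2,\qquad K=W_+\big((\tau_t)_2-(\tau_t)_1\big).
$$

The function $W$ is periodic in $x$, and $K=W_+W_{xx}$ by (2). Therefore

$$
\int K\,dx=-\int_{\{W>0\}}W_x^2\,dx\le0. \tag{5}
$$

Now fix $x$ and put $\theta=\int_{t_1}^{t_2}a\,dt$. Double integrals below are over the triangle $0<t_1<t_2<T$. We claim that

$$
\iint\frac K{d^2}\ \ge\ 2\iint_{\{\theta\ge2\}}\frac{W_+\tau_2}{d^3}-C\int_0^Ta^2\,dt. \tag{6}
$$

The left side converges because $K=O(d^2)$.

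*Error terms.* Let $a^*$ be the uncentred Hardy–Littlewood maximal function of $a\mathbf 1_{[0,T]}$, and put

$$
\mathcal E=\min(\theta,1)^2\,\frac{a_1+a_2}{d^2}.
$$

We have $\theta\le d\,a^*(t_i)$ for $i=1,2$. Also $\int_0^\infty\min(\lambda b,1)^2\lambda^{-2}d\lambda=2b$ for $b>0$. By the maximal theorem,

$$
\iint\mathcal E\le4\int_0^T aa^*\,dt\le C\int_0^Ta^2\,dt. \tag{7}
$$

Take a smooth function $\zeta=\zeta(\theta)\in[0,1]$, equal to $1$ for $\theta\le1$ and to $0$ for $\theta\ge2$. Split $K=\zeta K+(1-\zeta)K$.

*The part $\zeta K$.* Let $D=\partial_1+\partial_2$ and $G=\frac12\tau_1\tau_2W_+^2$. Since $\tau_2-\tau_1=\tau_1\tau_2(W-H)$ and $K=W_+D(\tau_2-\tau_1)$,

$$
K=DG+\tau_1\tau_2\Big[\big(\tfrac12W_+^2-W_+H\big)(q_1+q_2)-W_+(h_2-h_1)\Big].
$$

If $\theta\le2$, then $\rho$ varies by at most a factor $e^{\theta}$ on $[t_1,t_2]$. Consequently

$$
H+|W|\le C\rho_2\theta,\qquad |h_2-h_1|\le Ch_2\theta,\qquad 0\le G\le C\theta^2 .
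$$

Since $Dd=0$ and $D\theta=a_2-a_1$, it follows that

$$
\zeta K/d^2\ge D(\zeta G/d^2)-C\mathcal E.
$$

Integrate along the lines $d=\text{const}$. The boundary term at $t_2=T$ is nonnegative. The one at $t_1=0$ is at least $-Ca^*(d)^2$. Thus $\iint\zeta K/d^2\ge-C\int a^2dt$.

*The part $(1-\zeta)K$.* Since $U_t=\sigma$, almost everywhere we have

$$
K=\partial_2(W_+\tau_2)-\partial_1(W_+\tau_1)-\mathbf 1_{\{W>0\}}(\sigma_1\tau_1+\sigma_2\tau_2).
$$

Multiply by $(1-\zeta)/d^2$, which vanishes near the diagonal. By (3), the last term contributes at least $-\mathcal E$. Integrate the first two terms by parts. The boundary terms at $t_2=T$ and $t_1=0$ are both nonnegative, and the interior terms are

$$
\frac{2(1-\zeta)}{d^3}W_+(\tau_1+\tau_2)+\frac{\zeta'(\theta)}{d^2}W_+(a_1\tau_1+a_2\tau_2).
$$

On the support of $\zeta'$ we have $1\le\theta\le2$ and $W_+\tau_i\le C$. So the second expression is at least $-C\mathcal E$. Together with (7), this proves (6).

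*Conclusion.* Fix $t=t_2$, write $h=h(x,t)$, and suppose $t>12h$. If $d\ge6h$, then $\theta\ge2$. Indeed, otherwise the radius would be at most $eh$ on $[t_1,t_2]$, which gives $\theta\ge6/e>2$.

Use $W_+\ge H-\rho_2$, then Fubini's theorem, then the Cauchy–Schwarz inequality:

$$
\frac1{72}+\int_0^{t-6h}\frac{W_+}{d^3}\,dt_1\ \ge\ \int_0^{t-6h}\frac{H}{d^3}\,dt_1\ \ge\ \frac38\int_{6h}^{t/2}\frac{h(x,t-\lambda)}{\lambda^2}\,d\lambda\ \ge\ \frac{3\log^2(t/12h)}{16\,s(x,t)}.
$$

Multiply by $\tau(x,t)$ and integrate over $\{t>12h\}$. The result follows from (6), (5) and (3). ∎

**Corollary 5.** *Suppose $T_*=\infty$. There is $c>0$ such that, for arbitrarily small $\varepsilon>0$, one can find a time $t_*\le1/\varepsilon$ and a closed set of particles $S$ with*

$$
|S|\ge\varepsilon,\qquad \varepsilon\le h\le1/\varepsilon\ \text{ on }S\times[0,t_*],\qquad s(\cdot,t_*)\ge c\log^2(1/\varepsilon)\ \text{ on }S.
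$$

*Proof.* Here constants depend on the data, and $T$ is large. Consider the probability measure $d\mathbb P=\tau\,dx\,dt/(2\pi T)$ on $(\mathbb R/M\mathbb Z)\times[0,T]$. It satisfies $\int h^2d\mathbb P=M/2\pi$. By Markov's inequality and Proposition 4, there is a set $\mathcal G$ with $\mathbb P(\mathcal G)\ge1/4$ on which

$$
t\ge T/4,\qquad h\le C,\qquad s\ge c\log_+^2(T/48h).
$$

Split $\mathcal G$ into the sets $\mathcal G_j$ on which $2^j\le T/h<2^{j+1}$. Only indices with $T\le C2^j$ occur. So for large $T$, some such $j$ has $\mathbb P(\mathcal G_j)\ge2^{-j}$.

On $\mathcal G_j$ we have $s\ge cj^2$ and $\tau\le2^{2j+2}/T^2$. Hence the slice of $\mathcal G_j$ at some time $t_*\le T$ has measure at least $2\cdot2^{-3j}$.

Put $\varepsilon=2^{-5j}$. Since $|(1/h)_t|=|q|/2h\le a^2$, (3) gives $\int\sup_{t\le T}h^{-1}dx\le CT$. The particles with $\min_{t\le T}h<\varepsilon$ therefore have measure at most $CT\varepsilon\le2^{-3j}$. Remove them from the slice, and let $S$ be the closure of what remains.

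Lemma 3 gives $h\le1/\varepsilon$. Finally $t_*\le T\le1/\varepsilon$, and $\varepsilon\to0$ as $T\to\infty$. ∎

## 4. Large amplification constrains the initial radius

We write $B_\ell(x_0)=[x_0-\ell,x_0+\ell]$ and $B_\ell=B_\ell(0)$. The $C^k$ norm is the maximum of the sup norms of the derivatives of order at most $k$.

**Proposition 6.** *For each integer $k\ge2$ there is $N=N(k)\ge1$ with the following property. Let $0<\varepsilon\le\frac12$ and $0<r\le\varepsilon^N$. Consider a smooth solution on $[0,t_*]$ with*

$$
t_*\le1/\varepsilon,\qquad h_0\ge\varepsilon,\qquad \|h_0\|_{C^k_z}+\|u_0\|_{C^k_z}\le1/\varepsilon .
$$

*Suppose that a closed set of particles $S$ satisfies*

$$
|S|\ge\varepsilon,\qquad\varepsilon\le h\le1/\varepsilon\ \text{ on }S\times[0,t_*],\qquad s(\cdot,t_*)\ge(k+1)\log(1/r)\ \text{ on }S.
$$

*Then there are an interval $I$ of length $r$ and a polynomial $P$ of degree at most $k$ such that*

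$$
\big|\{z\in I:\ |h_0(z)-P(z)|\le\varepsilon^{-N}r^{k+1/4}\}\big|\ge\varepsilon^Nr .
$$

In this section, $\Lambda$ denotes $\varepsilon^{-C}$ for some $C$ that depends only on $k$ and may change from line to line. Since $\varepsilon\le\frac12$, it absorbs constants depending on $k$. The hypotheses give $M,\,M^{-1},\,E_0\le\Lambda$. The $C^k$ norms of the data in the mass coordinate are also at most $\Lambda$.

### Two lemmas

**Lemma 7.** *Let $f$ be smooth on a compact interval $I$ of length $\ell$, and let $A\subset I$ be closed with $|A|>0$. For each $j\ge0$ there is $\xi_j\in I$ with*

$$
|f^{(j)}(\xi_j)|\le(j+1)^{2j+1}|A|^{-j}\sup_A|f|. \tag{8}
$$

*Consequently, for $0\le j\le m$,*

$$
\ell^j\sup_I|f^{(j)}|\le C_m\Big((\ell/|A|)^m\sup_A|f|+\ell^m\sup_I|f^{(m)}|\Big). \tag{9}
$$

*Proof.* Choose $j+1$ points of $A$ at mutual distance at least $|A|/(j+1)$. The divided difference of $f$ at these points equals $f^{(j)}(\xi_j)/j!$ for some $\xi_j\in I$. This gives (8). Integrating from $\xi_j$, successively for $j=m-1,\dots,0$, gives (9). ∎

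**Lemma 8.** *In the setting of Proposition 6, let $0<\ell\le\min(1,M/2)$ and $t_0\le t_*$. Suppose that on $B_\ell(x_0)\times[0,t_0]$,*

$$
\varepsilon/2\le h\le2/\varepsilon,\qquad \ell^j|\partial_x^jV|\le1\quad(1\le j\le k).
$$

*Then at time $t_0$, for $x,x'\in B_{\ell/2}(x_0)$,*

$$
|\partial_x^jU(x)|\le\Lambda\ell^{1/2-j}\quad(1\le j\le k),\qquad|\partial_x^kU(x)-\partial_x^kU(x')|\le\Lambda\ell^{-k}|x-x'|^{1/2}.
$$

*Proof.* Put $y=(x-x_0)/\ell$, $\vartheta=t/\ell^2$ and $w=\ell^{1/2}u$. On $|y|\le1$,

$$
w_\vartheta=(\rho^2w_y)_y+\ell^{3/2}h_y,\qquad\rho_y=V_y-\ell^{1/2}w,\qquad\|w\|_{L^2}\le\sqrt{2E_0}.
$$

Initially $\|w\|_{H^k}\le\Lambda$. Fix intervals $(-1,1)\supset I_0\supset\dots\supset I_k=[-\frac12,\frac12]$, each compactly contained in the interior of the previous one. We show by induction on $j\le k$ that

$$
\sup_\vartheta\|w\|^2_{H^j(I_j)}+\sup_{J}\int_J\|w\|^2_{H^{j+1}(I_j)}d\vartheta\le\Lambda, \tag{10}
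$$

where $J$ ranges over the subintervals of $[0,t_0/\ell^2]$ of length at most one. For $j=0$, multiply the equation by $\varphi^2w$, with $\varphi$ a cutoff, and use the $L^2$ bound.

Assume (10) for $j-1$. The formula for $\rho_y$ shows that $\rho$, $\rho^2$ and $h$ are bounded by $\Lambda$ in $H^j(I_{j-1})$. Let $f=\varphi w$, where $\varphi=1$ on $I_j$ and $\varphi$ is supported inside $I_{j-1}$. Then

$$
f_\vartheta=(\rho^2f_y)_y+g,\qquad g=\varphi\ell^{3/2}h_y-(\rho^2\varphi'w)_y-\rho^2\varphi'w_y ,
$$

and $\|g\|_{H^{j-1}}\le\Lambda(1+\|w\|_{H^j(I_{j-1})})$. Moreover,

$$
\|\partial^j(\rho^2f_y)-\rho^2\partial^{j+1}f\|_{L^2}\le\Lambda\|f\|_{C^j}\le\Lambda\|\partial^jf\|_{L^2}^{1/2}\|\partial^{j+1}f\|_{L^2}^{1/2}.
$$

The energy estimate and Young's inequality give

$$
\frac d{d\vartheta}\|\partial^jf\|_{L^2}^2+\frac{\varepsilon^4}{16}\|\partial^{j+1}f\|_{L^2}^2\le\Lambda\big(1+\|w\|^2_{H^j(I_{j-1})}\big).
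$$

By induction, the right side has integral at most $\Lambda$ over each unit time interval. Also $\|\partial^jf\|_{L^2}\le\Lambda$ at $\vartheta=0$ and at some point of each unit interval. Integrating from these points proves (10).

The lemma follows from the embedding $H^k\subset C^{k-1,1/2}$ and the identity $\partial_x^jU=\ell^{1/2-j}\partial_y^{j-1}w$. ∎

### Proof of Proposition 6

There is a point of $S$, which we take to be $x=0$, such that

$$
|S\cap B_\ell|\ge\varepsilon\ell/M\qquad\text{for all }0<\ell\le M/2. \tag{11}
$$

Otherwise $S$ is covered by open arcs $B$ with $|S\cap B|<\varepsilon|B|/2M$. A minimal finite subcover has overlap at most two, which gives $|S|<\varepsilon$.

Write $[f](x,t)=f(x,t)-f(0,t)$ and $h_*(t)=h(0,t)$. Put $b=1+\sqrt{2E_0}$. By (4),

$$
[V]_t=\frac{[V]-[U]}{h+h_*},\qquad|[U]|\le b|x|^{1/2}. \tag{12}
$$

Set

$$
\kappa=k-\tfrac14,\qquad R(t)=r_0\,e^{-s(0,t)/\kappa},\qquad r_0=\varepsilon^{N_0}.
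$$

In Steps 1 and 2, $\Lambda$ does not depend on $N_0$. We take $N_0=N_0(k)$ so large that $r_0\le M/2$ and each of the finitely many expressions $\Lambda r_0^{1/4}$ in those steps is at most $\frac12$. We then take $N\ge N_0+3$.

Define $t_1$ by $R(t_1)=4r$. Then $s(0,t_1)\le k\log(1/r)$, so $t_1$ exists and $t_1<t_*$.

**Step 1. Nearby particles of $S$ have nearly equal $V$.** We claim that

$$
|[V](x,t)|\le2bR(t)^{1/2}\qquad\text{for }t\le t_1,\ x\in S\cap B_{R(t)}. \tag{13}
$$

Fix such $x$ and $t$, and let $\beta=bR(t)^{1/2}\ge r^{1/2}$. At the point $x$ we have $|[U]|\le\beta$ at all times. Initially $|[V]|\le\Lambda R(t)\le\beta$.

If (13) fails, there is a first time $t_0\le t$ with $|[V]|=2\beta$. Until then $|[\rho]|\le3\beta$. Both particles lie in $S$, so

$$
|s(x,t_0)-s(0,t_0)|\le\Lambda\beta\le1 .
$$

By (12), after $t_0$ the quantity $|[V]|$ increases and $[\rho]$ keeps the sign of $[V]$. Let $x'\in\{0,x\}$ be the particle with the larger radius. On $[t_0,t_*]$,

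$$
\partial_t\big(|[V]|-\beta\big)\ge\frac{|[V]|-\beta}{2h(x',\cdot)} .
$$

Since $s(x',t_*)-s(x',t_0)\ge\log(1/r)-1$, we obtain $|[V](x,t_*)|\ge e^{-1}r^{-1/2}$. But $|[V]|\le|[\rho]|+\beta\le\Lambda$. As $r\le r_0$, this is a contradiction.

**Step 2. Regularity on the shrinking interval.** Let $d(x,t)=R(t)-|x|$. We claim that

$$
d^k|\partial_x^kV|\le R^{1/4}\qquad\text{for }|x|\le R(t),\ t\le t_1. \tag{14}
$$

At $t=0$ this holds with an extra factor $\frac12$ on the right. By continuity, it suffices to assume (14) up to some time and to recover the factor $\frac12$ up to that time.

By (9), (11), (13) and (14), we have $|[V]|\le\Lambda R^{1/4}$ on $B_{R/2}$. We first extend this bound to $B_{R}$. Given $t$, let $t^-$ be the time at which $R(t^-)=2R(t)$, or $t^-=0$ if there is no such time. In both cases $|[V](\cdot,t^-)|\le\Lambda R(t)^{1/4}$ on $B_{R(t)}$. Moreover $\int_{t^-}^th_*^{-1}dt'\le2\kappa\log2$. Gronwall's inequality in (12) gives

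$$
|[V]|+|[\rho]|\le\Lambda R^{1/4}\qquad\text{on }B_{R}.
$$

In particular, $\varepsilon/2\le h\le2/\varepsilon$ there.

Apply (9) with $A=I=B_{d/2}(x)$. This gives $d^j|\partial_x^jV|\le\Lambda R^{1/4}\le1$ for $1\le j\le k$. Because $R$ decreases, Lemma 8 applies at each interior point $(x_0,t_0)$ with $\ell=d(x_0,t_0)/2$. Hence, for $1\le j\le k$,

$$
d^j|\partial_x^jU|\le\Lambda R^{1/2},\qquad d^j|\partial_x^j\rho|\le\Lambda R^{1/4}. \tag{15}
$$

Differentiate $V_t=\sqrt\rho$ exactly $k$ times:

$$
\partial_t\partial_x^kV=\frac{\partial_x^kV}{2h_*}+F,\qquad F=\Big(\frac1{2h}-\frac1{2h_*}\Big)\partial_x^kV-\frac{\partial_x^kU}{2h}+\Sigma .
$$

Here $\Sigma$ is a linear combination of terms $h^{1-2p}\prod_{i=1}^p\partial_x^{j_i}\rho$ with $p\ge2$, $j_i\ge1$ and $\sum j_i=k$. By (14), (15) and the bound on $[\rho]$, we have $d^k|F|\le\Lambda R^{1/2}$.

Integrate along the particle path, using $e^{-s(0,t)}=(R(t)/r_0)^\kappa$:

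$$
R(t)^\kappa\,\partial_x^kV(x,t)=r_0^\kappa\,\partial_x^kV(x,0)+\int_0^tR(t')^\kappa F(x,t')\,dt'. \tag{16}
$$

Multiply by $(d/R)^k=(1-|x|/R(t))^k$, which is nonincreasing in $t$. Since $t\le1/\varepsilon$,

$$
R^{-1/4}d^k|\partial_x^kV|\le\Lambda r_0^\kappa+\int_0^tR^{-1/4}d^k|F|\,dt'\le\Lambda r_0^{1/4}\le\tfrac12 .
$$

This proves (14). Now $N_0$ is fixed, and from here on $\Lambda$ also absorbs powers of $1/r_0$.

**Step 3. Polynomial approximation of $V(\cdot,0)$.** Let $t\le t_1$ and $|x|\le r$, so that $|x|\le R/4$. We claim that

$$
|F(x,t)-F(0,t)|\le\Lambda R^{1/2-k}(|x|/R)^{1/2}.
$$

By (15), $|[1/h]|\le\Lambda R^{1/4}|x|/R$. With (14), this handles the first term of $F$. The second term is handled by the same bound, (15), and the Hölder estimate of Lemma 8 with $x_0=0$ and $\ell=R/2$. The sum $\Sigma$ contains only derivatives of order less than $k$, so (15) gives $|\Sigma_x|\le\Lambda R^{-1/2-k}$. This proves the claim.

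Since $R\ge4r$, it follows that

$$
R^\kappa|F(x,t)-F(0,t)|\le\Lambda R^{-1/4}r^{1/2}\le\Lambda r^{1/4}.
$$

Let $g(x)=V(x,0)-(4r/r_0)^\kappa[V](x,t_1)$. By (16), $|g^{(k)}(x)-g^{(k)}(0)|\le\Lambda r^{1/4}$ on $B_r$. So on $B_r$, the function $g$ is within $\Lambda r^{k+1/4}$ of its Taylor polynomial of degree $k$.

On $S_r=S\cap B_r$, (13) gives

$$
|g-V(\cdot,0)|\le\Lambda r^{\kappa+1/2}=\Lambda r^{k+1/4}.
$$

Finally, $\rho_0=V(\cdot,0)-U(\cdot,0)$ and $|\partial_x^{k+1}U(\cdot,0)|\le\Lambda$. Hence there is a polynomial $P_1$ of degree at most $k$ with

$$
|\rho_0-P_1|\le\Lambda r^{k+1/4}\ \text{ on }S_r,\qquad\text{where } |S_r|\ge r/\Lambda .
$$

**Step 4. Return to the variable $z$.** Let $P_0$ be the Taylor polynomial of $\rho_0$ at $0$ of degree $k-1$. Then $|P_1-P_0|\le\Lambda r^k$ on $S_r$. By (9) with $m=k+1$,

$$
|(P_1-P_0)^{(j)}|\le\Lambda r^{k-j}\quad\text{on }B_r,\qquad 0\le j\le k .
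$$

So $\|P_1\|_{C^{k+1}(B_r)}\le\Lambda$. If $N$ is large, also $P_1\ge\varepsilon^2/2$ on $B_r$.

The initial mass coordinate satisfies $x'(z)=h_0(z)^2$. Thus $z\mapsto\sqrt{P_1(x(z))}$ has $C^{k+1}$ norm at most $\Lambda$ on the interval $\{z: x(z)\in B_r\}$, whose length is at most $\Lambda r$. Let $P$ be its Taylor polynomial of degree $k$ at a point of this interval. Then $|h_0-P|\le\Lambda r^{k+1/4}$ on a subset of measure at least $r/\Lambda$.

Cover the interval by at most $\Lambda$ intervals of length $r$, and let $I$ be the one containing the largest part of this subset. Taking $N$ large completes the proof. ∎

## 5. Proof of Theorem 1

Choose $k_n\to\infty$ so slowly that, for all large $n$,

$$
16(k_n+3)^2N(k_n)\le n,\qquad\|\bar h\|_{C^{k_n+1}}+\|\bar u\|_{C^{k_n+1}}\le2^n. \tag{17}
$$

The first condition does not involve the data, and it implies $k_n\le\sqrt n$. For real-analytic data the second condition then follows from the Cauchy estimates.

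Let $h_0=\bar h+\delta\Phi>0$ and $u_0=\bar u$, and suppose that $T_*=\infty$. Take $\varepsilon_0$, $t_*$ and $S$ from Corollary 5, with $\varepsilon_0$ as small as we please. Define $n$ by $r_{n-1}\le\varepsilon_0<r_{n-2}$. Thus $n$ is as large as we please. Put

$$
k=k_n,\qquad N=N(k),\qquad r=r_n,\qquad\varepsilon=r_{n-1}^{\,k+2}\le\varepsilon_0 .
$$

Then $r=\varepsilon^{n/(k+2)}\le\varepsilon^N$. Write

$$
h_0=h^{\rm low}+\delta r^{k+1/8}\cos(z/r)+h^{\rm high},
$$

where $h^{\rm low}$ consists of $\bar h$ and the terms of $\delta\Phi$ with index less than $n$. For large $n$,

$$
\|h^{\rm low}\|_{C^{k+1}}\le2^n+|\delta|r_{n-1}^{-k-1}\le\frac1{3\varepsilon},\qquad\|h_0-h^{\rm low}\|_{C^k}\le1,\qquad|h^{\rm high}|\le r^{k+1}.
$$

On $S$, again for large $n$,

$$
s(\cdot,t_*)\ge c\big((n-2)!\,\log2\big)^2\ge(n+1)\,n!\,\log2\ge(k+1)\log(1/r).
$$

So all the hypotheses of Proposition 6 hold.

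On the interval $I$ given by that proposition, replace $h^{\rm low}$ by its Taylor polynomial of degree $k$, and set $y=z/r$. We obtain a polynomial $\tilde P$ of degree at most $k$ such that

$$
|\cos y-\tilde P(y)|\le3|\delta|^{-1}\varepsilon^{-N}r^{1/8}
$$

on a closed set of measure at least $\varepsilon^N$, contained in an interval of length one.

Apply (8) with $j=k+1$ and $j=k+2$. These derivatives annihilate $\tilde P$. For large $n$, both $3/|\delta|$ and $(k+3)^{2k+5}$ are at most $1/\varepsilon$. So there are points $\xi,\xi'$ with $|\xi-\xi'|\le1$ and

$$
\max(|\sin\xi|,|\cos\xi'|)\le\varepsilon^{-(k+3)N-2}\,r^{1/8}\le\varepsilon^3\le\tfrac18 ,
$$

where we used (17).

The zeros of the sine and of the cosine are at least $\pi/2$ apart. So the left side is at least $\sin\frac{\pi/2-1}2>\frac14$, a contradiction. Hence $T_*<\infty$, and the solution pinches off by Lemma 3. Letting $\delta\to0$ gives density. ∎

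## 6. Proof of Theorem 2

We work in mass coordinates with $x\in\mathbb R/2\mathbb Z$, represented by $|x|\le1$. The resulting period in $z$ can be changed to $2\pi$ by the symmetry

$$
(h,u,z,t)\mapsto(\mu h,\ \mu^{-1/2}u,\ \mu^{1/2}z,\ \mu t),
$$

which preserves $h/(T_*-t)$.

Take $\rho_0$ even and $u_0$ odd. By uniqueness, $h$ and $\sigma$ remain even. A star denotes the value at $x=0$. Put $\omega=\sigma_t$ and $Y=\sigma_*/h_*$. From (2),

$$
\tau^2\omega=\sigma_{xx}-\tau^3(\sigma-h)\big(2\sigma-\tfrac32h\big), \tag{18}
$$

$$
h_*'=\tfrac12(1-Y),\qquad h_*Y'=\omega_*+\tfrac12Y(Y-1). \tag{19}
$$

Let $Q=\rho^{13}-\rho_*^{13}$. The next lemma gives estimates that do not depend on the radius of the neck.

**Lemma 9.** *For each $A\ge1$ there is $t_A>0$ with the following property. Suppose that initially*

$$
\|h\|_\infty,\ \|\sigma\|_\infty,\ \|\omega\|_{H^1}\le A,\qquad Q\ge2x^2 .
$$

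*Suppose also that $Y\le1.04$ on $[0,t_0]$, where $t_0<T_*$ and $t_0\le t_A$. Then on $[0,t_0]$ we have $Q\ge x^2$ and $|\omega_*(t)-\omega_*(0)|\le10^{-3}$.*

*Proof.* Assume, up to some time, that the three norms are at most $2A$ and that $Q\ge x^2$. The quotient $Q/x^2$ is continuous because $Q$ is smooth and even. It therefore suffices to improve these bounds strictly. Constants below depend only on $A$.

We have $c\le\tau\le|x|^{-2/13}$, so $\int\tau^6dx\le C$. Also $|\omega|\le C$, $|\tau_t|\le C\tau^2$ and $|h_t|\le C\tau^{1/2}$. Equation (18) and its time derivative give

$$
|\sigma_{xx}|\le C\tau^3,\qquad|\tau^2\omega_t-\omega_{xx}|\le C\tau^4 .
$$

Testing the second expression with $\omega_t$ gives

$$
\int\tau^2\omega_t^2\,dx+\frac d{dt}\int\omega_x^2\,dx\le C\int\tau^6dx\le C .
$$

Hence, for $t\le1$,

$$
\|\omega_x(t)\|_2^2\le\|\omega_x(0)\|_2^2+Ct,\qquad\|\omega(t)-\omega(0)\|_2\le Ct^{1/2}.
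$$

By interpolation, $\|\omega(t)-\omega(0)\|_\infty\le Ct^{1/4}$. Since $\sigma_t$ and $\rho_t=h-\sigma$ are bounded, all three norm bounds improve if $t_A$ is small. The bound on $\omega_*$ follows as well.

It remains to improve the bound on $Q$. With $\psi(\xi)=\xi^{25/2}-\sigma_*\xi^{12}$,

$$
Q_t=13\big(\psi(\rho)-\psi(\rho_*)\big)-13\rho^{12}(\sigma-\sigma_*).
$$

Because $12Y<25/2$, the function $\psi$ is increasing on $[\rho_*,\infty)$. So the first term is nonnegative.

Suppose that $Q(x,t)\le2x^2$ at some $x>0$. For $0<x'\le x$,

$$
\rho(x')^{13}\ge\rho_*^{13}+x'^2\ge\tfrac12(x'/x)^2\rho(x)^{13}.
$$

Since $\sigma_x(0,t)=0$, this gives

$$
|\sigma(x)-\sigma_*|\le Cx\int_0^x\tau^3dx'\le Cx^2\tau(x)^3 .
$$

Thus $Q_t\ge-Cx^2$ wherever $Q\le2x^2$. It follows that $Q\ge(2-Ct)x^2$, which improves the last bound. ∎

**A family of data.** For $0<\eta\le\frac12$, let

$$
\rho_0(x)=\big(\eta^{26}+2\sin^2(\pi x/2)\big)^{1/13}.
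$$

This function is analytic, $h_0(0)=\eta$, and $Q\ge2x^2$ initially. For $\lambda\in[1,1.05]$, solve

$$
\tilde\sigma''=-\frac{\tau_0^2}{100}+\tau_0^3(\tilde\sigma-h_0)\big(2\tilde\sigma-\tfrac32h_0\big),\qquad\tilde\sigma(0)=\lambda\eta,\quad\tilde\sigma'(0)=0 .
$$

While $|\tilde\sigma|\le1$, the right side is bounded by the integrable function $C|x|^{-6/13}$. So the solution exists, is even, and satisfies $|\tilde\sigma|,|\tilde\sigma'|\le1$ on an interval $|x|\le x_0\le\frac12$ independent of $\eta$ and $\lambda$.

Fix an even cutoff $\chi$ supported in $(-x_0,x_0)$ and equal to one on $B_{x_0/2}$. Fix also a nonzero even bump $\chi_1\ge0$ supported in $x_0<|x|<1$. Put

$$
\sigma_0=\chi\tilde\sigma+c_1\chi_1,\qquad u_0(x)=\int_0^x\tau_0^2(\sigma_0-h_0)\,dx',
$$

where $c_1$ is chosen so that $u_0$ is periodic. The constant $c_1$ is bounded uniformly, because $\tau_0\ge\frac12$ and $\int\tau_0^2\,dx\le C$.

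By (18), $\omega(\cdot,0)=-1/100$ on $B_{x_0/2}$. Outside this interval, $\omega(\cdot,0)$ is uniformly bounded in $C^1$. Hence the norm bounds of Lemma 9 hold strictly, for some $A$ independent of $\eta$ and $\lambda$. Fix $\eta<t_A/200$.

Now replace each $u_0$ by its convolution with the periodic heat kernel at one very small time. The data become analytic, in $x$ and hence in $z$. The family is compact in $C^\infty$, so we may arrange the following:

- The initial hypotheses of Lemma 9 still hold.
- $|\omega_*(0)+0.01|\le10^{-3}$.
- $Y(0)$ depends continuously on $\lambda$ and passes from below $1.01$ to above $1.04$.

Restrict $\lambda$ to a closed interval on which $Y(0)\in[1.01,1.04]$, with the two extreme values attained at its endpoints.

**Shooting.** We use Ważewski's argument. As long as $Y$ stays in $[1.01,1.04]$, (19) gives

$$
-\tfrac1{50}\le h_*'\le-\tfrac1{200}. \tag{20}
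$$

This can last only for times $t<200\eta<t_A$. So Lemma 9 applies, and $-0.012\le\omega_*\le-0.008$.

The function $\frac12Y(Y-1)$ equals $0.00505$ at $Y=1.01$ and $0.0208$ at $Y=1.04$. By (19), $Y'<0$ at the lower endpoint and $Y'>0$ at the upper one. Thus $Y$ crosses an endpoint transversally as soon as it reaches one.

By continuous dependence, the parameters for which $Y$ first exits through the lower endpoint, before $T_*$, form a relatively open set. The same is true for the upper endpoint. These two sets are disjoint and nonempty. Since the parameter interval is connected, some $\lambda$ belongs to neither.

For this $\lambda$, (20) holds on all of $[0,T_*)$, so $T_*\le200\eta$. Since $Q\ge x^2$, the minimal radius is $h_*$. It tends to zero by Lemma 3. Integrating (20) from $t$ to $T_*$ gives the stated rate.

Finally, $h\ge|x|^{1/13}$ and $|z|=\big|\int_0^x\tau\,dx'\big|\le C|x|^{11/13}$. Hence $h\ge c|z|^{1/11}$. ∎

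**Remark.** The potential $U$ comes from integrating the momentum equation in the mass variable. This device goes back to Kazhikhov and Shelukhin [9], who used it to bound the density from below.
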